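\documentclass[oneside,leqno,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\gh{\mathfrak{h}}
\def\gn{\mathfrak{n}}
\def\gV{\mathfrak{V}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\ev{{\rm ev}}
\def\Span{{\rm Span}\,}
\def\Hom{{\rm Hom}}
\def\eps{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\title{Quantum Algorithms for Hidden Subgroups of\\ Nilpotent Groups of Bounded Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a polynomial time quantum algorithm for the hidden subgroup problem in
finite nilpotent groups of any fixed class, with no restriction on the primes
or on the exponent. We first move the problem to a group of polynomial curves,
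where the hidden subgroup is stable under dilations. Then we descend a
filtration of that group, measuring and cancelling a central character at each
step. Next, we allow a solvable normal subgroup of bounded exponent and derived
length. Finally, we obtain a dichotomy: in every variety of solvable groups,
either the hidden subgroup problem has a polynomial time quantum algorithm or
it is at least as hard as the dihedral hidden subgroup problem.
\end{abstract}

\section{Introduction}

The hidden subgroup problem is well understood for finite abelian groups
\cite{S1997}, \cite{Ki1995}. A function $f$ on a finite group $G$ {\em hides}
a subgroup $H$ if $f(x) = f(y)$ exactly when $xH = yH$. The problem is to find
generators of $H$, given an oracle for $f$, in time polynomial in $\log |G|$.
When $G$ is abelian a quantum computer does this by sampling the characters
that occur in ${\rm Ind}_H^G(1)$. For arbitrary $G$, polynomially many oracle
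calls still suffice \cite{EHK2004}, but polynomial running time is known only
for special families. The dihedral groups, which are tied to lattice problems
\cite{R2004}, have a subexponential algorithm \cite{Ku2005}.
\medskip

Nilpotent groups are the natural next case. Bacon, Childs and van Dam
\cite{BCD2005} solved the problem for $\Z_p^r \rtimes \Z_p$ with $r$ fixed,
in particular for the Heisenberg group. Ivanyos, Sanselme and Santha
\cite{ISS2012} solved it for all groups of class two. In higher class there
are algorithms for certain semidirect products \cite{IS2017}, and for groups
of bounded class whose order has bounded prime factors \cite{II2024}. Friedl,
Ivanyos, Magniez, Santha and Sen \cite{FIMSS2014} treated solvable groups whose
commutator subgroup has bounded exponent and derived length. To our knowledge
the problem has remained open for general $p$--groups of class three with $p$
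large, and for unitriangular matrices of an arbitrary fixed size over $\F_p$.
See \cite{P2026} for a recent discussion of the unitriangular groups.
\medskip

Here we solve the problem in polynomial time for {\em all finite nilpotent
groups of class at most $c$}, for each fixed $c$. That is Theorem
\ref{nilpotent}. More generally, we solve it whenever a fixed term of the
lower central series has bounded exponent and derived length. Among varieties
of solvable groups one cannot go further without solving the dihedral problem.
The degree of our polynomial grows with $c$, and we prove nothing new about
dihedral groups.
\medskip

Our approach resembles the stepwise method of Wolf \cite{W2012}. He filters a
nilpotent Lie group by normal subgroups and attaches a central character
$\lambda_r$ to each layer. He builds representations one layer at a time by
tensor products, and he uses this to analyze ${\rm Ind}_\Gamma^N(1)$. We use
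a similar recursion to take ${\rm Ind}_H^G(1)$ apart. We measure $\lambda_r$ in
several copies, and then form a tensor product in which the layer acts
trivially, so that only a representation of the quotient remains. Our layers
are central, so we do not need his square integrability conditions.
\medskip

Several pieces of this scheme are already in the quantum literature.
Cancellation of central characters appears in \cite{B2008} and \cite{ISS2012},
and descent along a central series in \cite{II2024}. The descent in
\cite{II2024} needs a subset of the measured characters with sum zero, and that
is what confines it to small primes. For large primes one wants to rescale the
characters first, as in \cite{ISS2012} and \cite{IS2017}. But a nilpotent
group need not have dilations, and when it does they usually move the hidden
subgroup. The new step is Lemma \ref{vandermonde}, which removes both
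difficulties at once.
\medskip

The upper triangular matrices show the whole mechanism, so we treat them first.
Section \ref{dilations} constructs the dilations and Section \ref{cancel}
carries out the descent. Section \ref{small} handles layers of small exponent
by the method of \cite{FIMSS2014}; we include proofs because we need a
particular form of their reduction.
\medskip

In Section \ref{general} we pass to arbitrary nilpotent groups of bounded
class, following a reduction from \cite{ISS2012}. In Section \ref{varieties}
we prove the extension to solvable groups and the dichotomy for varieties.
\medskip

Section \ref{appendix} is an appendix with a short proof of the result of
Ivanyos and Santha on diagonal equations that is used in Section \ref{cancel}.

\section{Dilations for Upper Triangular Matrices}\label{dilations}

Fix $\ell \geqq 2$, put $c = \ell - 1$, and let $p > c$ be prime. Let $\gn$ be
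the Lie algebra of strictly upper triangular $\ell\times\ell$ matrices over
$\F_p$, and let $N = \exp(\gn)$ be the unitriangular group. Since $p > c$, the
Lazard correspondence \cite{L1954}, \cite[Chapter 10]{Kh1998} applies: the
subgroups of $N$ are exactly the sets $H = \exp(\gh)$ with $\gh$ a subalgebra.
The ideals $\gn_r = \Span\{e_{i,j} \mid j - i \geqq r\}$ satisfy
\begin{equation}\label{filtration}
\gn = \gn_1 \supset \gn_2 \supset \dots \supset \gn_{c+1} = 0
\quad\text{ and }\quad [\gn_r,\gn_s] \subset \gn_{r+s}\,.
\end{equation}

The automorphisms $e_{i,j} \mapsto a^{j-i}e_{i,j}$ are of no direct use to us.
For example they move the subalgebra spanned by $e_{1,2} + e_{2,4}$. So we
introduce a variable $t$ and form
\begin{equation}\label{cover}
\widehat\gn = \gn_1t + \gn_2t^2 + \dots + \gn_ct^c \subset \gn\otimes\F_p[t]
\quad\text{ and }\quad \widehat N = \exp(\widehat\gn).
\end{equation}
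By (\ref{filtration}), $\widehat\gn$ is a graded Lie algebra of class at most
$c$, and $\dim\widehat\gn \leqq c\dim\gn$. The group $\widehat N$ consists of
the unitriangular matrices whose $(i,j)$ entry, for $i < j$, is a polynomial of
degree at most $j - i$ with no constant term. Groups of polynomial curves of
this kind go back to Lazard \cite{L1954}.
\medskip

Evaluation at $t = s \in \F_p$ is a homomorphism $\ev_s: \widehat N \to N$.
For $a \in \F_p^\times$ the substitution $t \mapsto at$ is an automorphism
$\delta_a$ of $\widehat N$.

\begin{lemma}\label{vandermonde}
Let $H = \exp(\gh)$ be any subgroup of $N$, and let
$\widehat H = \bigcap_{s=1}^c \ev_s^{-1}(H)$. Then
$$
\widehat H = \exp\bigl(\gh t + (\gh\cap\gn_2)t^2 + \dots
   + (\gh\cap\gn_c)t^c\bigr).
$$
In particular $\widehat H$ is stable under every $\delta_a$.
\end{lemma}

\begin{proof}
The element $\exp(\sum x_rt^r)$ lies in $\widehat H$ if and only if
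$\sum_r s^rx_r = 0$ in the vector space $\gn/\gh$ for $s = 1, \dots, c$. These
values of $s$ are distinct and nonzero in $\F_p$, so the matrix
$(s^r)_{1\leqq s,r\leqq c}$ is invertible. Thus the condition is that every
$x_r$ lie in $\gh$.
\end{proof}

Let $G_r$ be the quotient of $\widehat N$ by the normal subgroup
$\exp(\sum_{j>r}\gn_jt^j)$, and let $H_r$ be the image of $\widehat H$ in
$G_r$. We have a chain of surjections
$\widehat N = G_c \to G_{c-1} \to \dots \to G_0 = 1$ such that
\begin{equation}\label{setup}
\begin{aligned}
&\text{(a) the kernel $Z_r \cong \gn_r$ of $G_r \to G_{r-1}$ is central in
   $G_r$ and is an $\F_p$--vector space,}\\
&\text{(b) each $\delta_a$ acts on $G_r$, preserves $H_r$, and is
   multiplication by $a^r$ on $Z_r$,}\\
&\text{(c) $G_1$ is the additive group of $\gn$, and $H_1 = \gh$.}
\end{aligned}
\end{equation}
Note that the abelian group at the end of the chain is all of $\gn$, rather
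than $\gn/[\gn,\gn]$. So $H_1$ determines $H$.

\section{Cancellation of Central Characters}\label{cancel}

We carry the hidden subgroup from one group to the next by means of a matrix
coefficient. Write $1_H$ for the indicator function of $H$.

\begin{definition}\label{vector}
{\rm An {\it $H$--vector} for $G$ is a unit vector $\psi$ in a unitary
representation $\rho$ of $G$ such that
$\langle\psi,\rho(g)\psi\rangle = 1_H(g)$ for all $g \in G$. We always assume
that $\psi$ comes with a circuit for
$\ket{g}\otimes v \mapsto \ket{g}\otimes\rho(g)v$. The representation space
may be a subspace of the register that holds $\psi$.}\hfill$\diamondsuit$
\end{definition}

An $H$--vector is fixed by $H$. For any subgroup $S \subset G$ it is also an
$(H\cap S)$--vector for $S$. If $f$ hides $H$, then one oracle call prepares
the $H$--vector
\begin{equation}\label{oracle}
\psi = |G|^{-1/2}{\sum}_{x\in G}\ket{x}\ket{f(x)},
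\quad\text{ where }\quad \rho(g)\ket{x}\ket{y} = \ket{xg^{-1}}\ket{y}.
\end{equation}
Indeed $\langle\psi,\rho(g)\psi\rangle$ is the proportion of $x$ with
$f(xg) = f(x)$.
\medskip

Let $A \subset G$ be an elementary abelian $p$--subgroup with a known basis,
and let $A^*$ be its dual vector space. Put $\omega = e^{2\pi\sqrt{-1}/p}$.
To {\em measure the character of $A$} is to measure the projections
$$
P_\lambda = |A|^{-1}{\sum}_{a\in A}\,\omega^{-\lambda(a)}\rho(a),
\qquad \lambda \in A^*.
$$
One applies $\rho$ under the control of a uniform superposition over $A$,
Fourier transforms the control register, and reads it \cite{Ki1995}. Fourier
transforms can be made exponentially accurate at polynomial cost, so we treat
them as exact.

\begin{lemma}\label{sample}
Measuring the character of $A$ on an $H$--vector gives a uniformly random
element $\lambda$ of $(H\cap A)^\perp$. If $A$ is central, the resulting unit
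vector $\psi_\lambda$ satisfies
$$
\langle\psi_\lambda,\rho(g)\psi_\lambda\rangle =
\begin{cases}
\omega^{\lambda(a)} & \text{if } g = ha \text{ with } h\in H,\ a \in A,\\
0 & \text{if } g \notin HA.
\end{cases}
$$
\end{lemma}

\begin{proof}
We have $\langle\psi,\rho(g)P_\lambda\psi\rangle
= |A|^{-1}\sum_a\omega^{-\lambda(a)}1_H(ga)$. For $g = 1$ this is
$|H\cap A|/|A|$ if $\lambda$ vanishes on $H\cap A$, and is $0$ otherwise. For
$g \notin HA$ it is $0$. If $A$ is central then $P_\lambda$ commutes with
$\rho(G)$. So the expression equals
$\langle P_\lambda\psi,\rho(g)P_\lambda\psi\rangle$, and $H$ fixes
$P_\lambda\psi$. The assertions follow.
\end{proof}

A list of $\dim A + \lceil\log_2(1/\eps)\rceil$ independent samples spans
$(H\cap A)^\perp$ with probability at least $1 - \eps$, and then determines
$H\cap A$. That is the abelian algorithm.
\medskip

The cancellation depends on the following result. Put
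$k_d(m) = (m+1)^{1 + 2^{d-1}\lceil\log_2 d\rceil}$.

\begin{lemma}[Ivanyos and Santha \cite{IS2017}]\label{diagonal}
Fix $d$. Given $k = k_d(m)$ vectors $v_1, \dots, v_k \in \F_p^m$, a classical
algorithm finds $a_1, \dots, a_k \in \F_p$, not all zero, with
$\sum a_i^dv_i = 0$. Its expected running time is polynomial in $m$ and
$\log p$.
\end{lemma}

A {\em source} of $H$--vectors is a procedure that returns an $H$--vector,
with its circuit, on each run. Different runs may return different vectors in
different representations. Here is the recursion step.

\begin{proposition}\label{descent}
Assume {\rm (\ref{setup})}, let $2 \leqq r \leqq c$, and put
$k = k_r(\dim Z_r)$. A source of $H_r$--vectors for $G_r$ yields a source of
$H_{r-1}$--vectors for $G_{r-1}$. Each new run uses $k$ old runs, and each new
circuit uses at most $k$ old circuits.
\end{proposition}

\begin{proof}
Run the source $k$ times and measure the character of $Z_r$ on each output.
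We obtain $\lambda_i \in Z_r^*$, and unit vectors $\psi_i$ in representations
$\rho_i$ on which $Z_r$ acts by the scalars $\omega^{\lambda_i(z)}$. Use Lemma
\ref{diagonal} to solve $\sum a_i^r\lambda_i = 0$. The set
$I = \{i \mid a_i \ne 0\}$ is not empty. Keep the registers indexed by $I$ and
define
$$
\psi = {\bigotimes}_{i\in I}\,\psi_i \quad\text{ and }\quad
\rho(g) = {\bigotimes}_{i\in I}\,\rho_i(\delta_{a_i}g).
$$
By (\ref{setup})(b), an element $z \in Z_r$ acts by
$\omega^{\sum a_i^r\lambda_i(z)} = 1$. Thus $\rho$ is a representation of
$G_{r-1}$, and we implement it by choosing any lift to $G_r$.
\medskip

Each $\delta_{a_i}$ with $i \in I$ is an automorphism that preserves $H_r$ and
$Z_r$. By Lemma \ref{sample}, every factor of
$$
\langle\psi,\rho(g)\psi\rangle
= {\prod}_{i\in I}\langle\psi_i,\rho_i(\delta_{a_i}g)\psi_i\rangle
$$
is $1$ when $g \in H_r$ and is $0$ when $g \notin H_rZ_r$. So $\psi$ is an
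$H_{r-1}$--vector.
\end{proof}

\begin{proposition}\label{recover}
One can find $H \subset N$, with probability at least $1 - \eps$, from
\begin{equation}\label{count}
c\,\bigl(\dim\gn + \lceil\log_2(2/\eps)\rceil\bigr)
\prod_{r=2}^c k_r(\dim\gn_r)
\end{equation}
copies of an $H$--vector. For fixed $c$ the number of steps is polynomial in
$\dim\gn$, $\log p$ and $\log(1/\eps)$.
\end{proposition}

\begin{proof}
Let $\psi$ be an $H$--vector in $\rho$, and put
$\widehat\rho = \bigotimes_{s=1}^c\rho\circ\ev_s$. Then
$$
\langle\psi^{\otimes c},\widehat\rho(g)\psi^{\otimes c}\rangle
= {\prod}_{s=1}^c 1_H(\ev_s(g)) = 1_{\widehat H}(g).
$$
This is a source of $H_c$--vectors for $G_c$. Apply Proposition \ref{descent}
for $r = c, c-1, \dots, 2$. By (\ref{setup})(c) we arrive at a source of
$\gh$--vectors for the additive group of $\gn$, and the abelian algorithm finds
$\gh$. There are $c - 1$ steps in the recursion and each multiplies the cost
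by a polynomial.
\end{proof}

Combining this with (\ref{oracle}), we have the result for triangular matrices.

\begin{theorem}\label{triangular}
Fix $\ell$. For primes $p \geqq \ell$, the hidden subgroup problem in the group
of unitriangular $\ell\times\ell$ matrices over $\F_p$ has a bounded error
quantum algorithm that runs in time polynomial in $\log p$. The number of
oracle calls is bounded independently of $p$.
\end{theorem}

\section{Layers of Small Exponent}\label{small}

From now on $G$ is a solvable black-box group with unique encoding. Thus each
element is named by one bit string, products and inverses are supplied by
oracles, and the input is a list of generators. Let $n$ be the length of the
input, so $|G| \leqq 2^n$.
\medskip

We use the following standard facts \cite{Wa2001}, \cite{IMS2003}. In quantum
polynomial time, with exponentially small error, one can compute orders and
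normal closures in $G$, test membership constructively, and decompose abelian
sections into cyclic factors. One can also refine a subnormal series to a
composition series and find the exponent vector of an element with respect to
it. Exponent vectors give the uniform superposition needed in (\ref{oracle}),
and they give unique names to the elements of any section of $G$. In
particular one can compute derived series, lower central series, and kernels of
homomorphisms to abelian groups.

\begin{definition}\label{tractable}
{\rm A family of groups is {\it tractable} if there is a quantum algorithm
which, given a group $G$ in the family and identical copies of an $H$--vector
for $G$, finds $H$ with probability at least $1 - \eps$. The numbers of copies
and of steps must be polynomial in $n$ and $\log(1/\eps)$. A use of the circuit
for $\rho$, or a controlled swap of two registers, counts as one
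step.}\hfill$\diamondsuit$
\end{definition}

By (\ref{oracle}), the hidden subgroup problem in a tractable family has a
polynomial time quantum algorithm.
\medskip

For the rest of this section $p$ is a fixed prime, $A$ is an elementary abelian
normal $p$--subgroup of $G$, and $\psi$ is an $H$--vector. We find $H\cap A$
by the abelian algorithm and choose a complement $A_0 \cong \F_p^m$ to it in
$A$. The vectors $u_x = \rho(x)\psi$, for $x \in A_0$, are orthonormal. The
next two proofs follow \cite{FIMSS2014}.

\begin{lemma}\label{translation}
Let $\eta > 0$. For some $k = O((m+1)^{p-1} + \log(1/\eta))$ there is a
polynomial time measurement on $u_a^{\otimes k}\otimes u_0^{\otimes k}$ that
returns $a$ with probability at least $1 - \eta$, for every $a \in A_0$.
\end{lemma}

\begin{proof}
Let $A_0$ act on two registers by $\sigma(x) = \rho(x)\otimes\rho(-x)$. Then
$v = u_0\otimes u_a$ is a $\{0\}$--vector and $\sigma(a)v = u_a\otimes u_0$.
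So a controlled swap prepares $(\ket{0}v + \ket{1}\sigma(a)v)/\sqrt2$.
Measuring the character of $A_0$ gives a uniform $\lambda \in A_0^*$ and leaves
the control qubit in the state $(\ket{0} + \omega^{\lambda(a)}\ket{1})/\sqrt2$.
Measure that qubit in the Hadamard basis, and call $\lambda$ {\em marked} if
the outcome is $(\ket{0} - \ket{1})/\sqrt2$. This has probability
$\sin^2(\pi\lambda(a)/p)$. If $a = 0$ nothing is ever marked, and if $a \ne 0$
each trial is marked with probability $1/2$. So we may assume $a \ne 0$.
\medskip

Let $W$ be the space of polynomials on $A_0^*$, of degree at most $p - 1$, that
vanish at every $\lambda$ marked so far. It contains
$Q_a(\lambda) = 1 - \lambda(a)^{p-1}$, and $\dim W \leqq (m+1)^{p-1}$. A
polynomial of degree at most $p - 1$ that vanishes on the hyperplanes
$\lambda(a) = 1, \dots, p-1$ is a scalar multiple of $Q_a$. So if $Q \in W$ is
not such a multiple, then $Q(\lambda)\lambda(a)$ is a nonzero function of
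degree at most $p$.
\medskip

A monomial of top degree in the reduced form of that function involves at most
$p$ variables, and it survives when the other variables are fixed. Hence the
function is nonzero on a proportion at least $p^{-p}$ of $A_0^*$. As long as
$\dim W > 1$, each trial therefore lowers $\dim W$ with probability at least
$p^{-p}\sin^2(\pi/p)$. After the stated number of trials $W = \F_pQ_a$, except
with probability $\eta/2$. The coefficients of $\lambda(a)^{p-1}$ give $a$ up
to a scalar. Swap tests of $u_a$ against $u_x$, for the $p - 1$ remaining
candidates $x$, then identify $a$.
\end{proof}

\begin{proposition}\label{layer}
Fix $p$, and consider groups $G$ given together with an elementary abelian
normal $p$--subgroup $A$. If the quotients $G/A$ form a tractable family, then
so do the groups $G$.
\end{proposition}

\begin{proof}
Let $P_0$ be the projection onto the $A$--fixed vectors of $\rho^{\otimes k}$.
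The group $G/A$ acts on its image. Put
$$
\psi' = |A_0|^{1/2}P_0\psi^{\otimes k}
      = |A_0|^{-1/2}{\sum}_{x\in A_0}u_x^{\otimes k}.
$$
Then $\langle\psi',\rho^{\otimes k}(g)\psi'\rangle
= |H\cap A|^{-1}\sum_{a\in A}1_H(ga) = 1_{HA}(g)$. So $\psi'$ is an
$(HA/A)$--vector for $G/A$.
\medskip

To prepare it, use $2k$ copies of $\psi$ to form
$|A_0|^{-1/2}\sum_x\ket{x}\otimes u_x^{\otimes k}\otimes u_0^{\otimes k}$.
Run the algorithm of Lemma \ref{translation} as a unitary circuit, subtract its
answer from the first register, and run the circuit backwards. Each summand is
then within $2\sqrt\eta$ of
$\ket{0}\otimes u_x^{\otimes k}\otimes u_0^{\otimes k}$. So the whole state is
within $2\sqrt{\eta|A_0|}$ of $\ket{0}\otimes\psi'\otimes u_0^{\otimes k}$.
\medskip

The number $T$ of copies needed by the algorithm for $G/A$ does not depend on
$k$. Choose $\eta$ with $2T\sqrt{\eta|A_0|} \leqq \eps/4$. Then $k$ is still
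polynomial in $n$ and $\log(1/\eps)$, and we obtain generators of $HA/A$.
\medskip

Lift each generator to an element $g \in HA$. Then $\rho(g)\psi = u_a$ for a
unique $a \in A_0$. Lemma \ref{translation} finds $a$, and $a^{-1}g \in H$.
These elements and $H\cap A$ generate $H$.
\end{proof}

We may apply Proposition \ref{layer} any bounded number of times, with primes
from any fixed finite set.

\section{General Theory}\label{general}

Fix $c$, and write $\gamma_1(G) = G$ and $\gamma_{r+1}(G) = [\gamma_r(G),G]$.
The construction in Sections \ref{dilations} and \ref{cancel} used only the
Lazard correspondence and (\ref{filtration}). We now verify that a general
$p$--group of class at most $c$ has enough sections to which either that
construction or Proposition \ref{layer} applies.

\begin{lemma}\label{socle}
Let $P$ be a $p$--group of class at most $c$. In quantum polynomial time one
can compute a subgroup $E \subset P$ that contains every element of order $p$,
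in such a way that the groups $E$, for all $p$ and $P$, form a tractable family.
\end{lemma}

\begin{proof}
First let $p > c$. The Lazard correspondence makes the set $P$ into a Lie ring
of class at most $c$, whose subrings are the subgroups of $P$. The product is
given by the Campbell--Hausdorff formula. Conversely, sum and bracket are fixed
products of rational powers of group commutators, with denominators prime to
$p$ \cite[Chapter 10]{Kh1998}. So they are computable. The generators along a
composition series also generate the additive group. We can therefore compute
$E = \{x \mid px = 0\}$, together with a basis and structure constants for it
as a Lie algebra $\gn$ over $\F_p$.
\medskip

Let $\gn_r$ be the lower central series of $\gn$. It satisfies
(\ref{filtration}). Define $\widehat\gn$ by (\ref{cover}), where $\exp$ now
means the Campbell--Hausdorff group on the same set. Evaluations and dilations
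are Lie algebra homomorphisms, and hence group homomorphisms. So Lemma
\ref{vandermonde} and (\ref{setup}) hold, with the same proofs, and Proposition
\ref{recover} applies to $N = E$.
\medskip

Now let $p \leqq c$. Put $E_0 = P$ and
$E_{j+1} = \{x \in E_j \mid x^p \in [E_j,E_j]\}$. Each $E_j$ is a computable
subgroup that contains all elements of order $p$. The chain becomes stationary,
say at $E$, within $n$ steps. Then $E/[E,E]$ has exponent dividing $p$. So does
each $\gamma_r(E)/\gamma_{r+1}(E)$, being a quotient of a tensor power of
$E/[E,E]$. Thus $c$ applications of Proposition \ref{layer} reduce $E$ to the
trivial group.
\end{proof}

\begin{lemma}\label{normalizer}
If $G$ is nilpotent of class at most $c$ and $K \subset G$ is a given subgroup,
then its normalizer $N_G(K)$ can be computed in quantum polynomial time.
\end{lemma}

\begin{proof}
This is trivial for $c = 1$. Let $Z = \gamma_c(G)$. By induction, applied to
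$G/Z$, we know $N_G(KZ)$, and it contains $N_G(K)$. Dividing by the central
subgroup $K\cap Z$, we may assume that $KZ = K\times Z$. For $g \in N_G(KZ)$
and $x \in K$ write $g^{-1}xg = \alpha_g(x)z_g(x)$ with $\alpha_g(x) \in K$ and
$z_g(x) \in Z$. Then $z_g \in \Hom(K,Z)$ and
$$
z_{gh}(x) = z_g(x)\,z_h(\alpha_g(x)).
$$
Put $K_i = K\cap\gamma_i(G)$ and
$S_i = \{g \in N_G(KZ) \mid z_g(K_i) = 1\}$. Thus $S_c = N_G(KZ)$ and
$S_1 = N_G(K)$. If $i < c$ and $x \in K_i$ then $\alpha_g(x) \in xK_{i+1}$.
It follows that $g \mapsto z_g|_{K_i}$ is a homomorphism from $S_{i+1}$ to the
abelian group $\Hom(K_i,Z)$, with kernel $S_i$. We evaluate it on generators of
$K_i$ and compute these kernels in turn.
\end{proof}

\begin{theorem}\label{nilpotent}
For each fixed $c$, the finite nilpotent groups of class at most $c$ form a
tractable family. In particular their hidden subgroup problem can be solved by
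a quantum algorithm, with error probability at most $\eps$, in time polynomial
in $n$ and $\log(1/\eps)$.
\end{theorem}

\begin{proof}
Factor $|G|$ \cite{S1997} and take powers of the generators to get the Sylow
subgroups. Since $H$ is the product of its intersections with them, we may
assume that $G$ is a $p$--group.
\medskip

Suppose that we know a subgroup $K \subset H$; we start with $K = 1$. Compute
$P = N_G(K)/K$ by Lemma \ref{normalizer}, and then $E \subset P$ by Lemma
\ref{socle}. The group $P$ acts on the $K$--fixed vectors of $\rho$. The given
$H$--vector is one of those, and it is an $(N_H(K)/K)$--vector for $P$.
Restricting to $E$, we find $E\cap(N_H(K)/K)$.
\medskip

If $K \ne H$ then $N_H(K) \ne K$, because $H$ is a $p$--group. In that case
$N_H(K)/K$ has an element of order $p$, and the intersection is nontrivial. So
if the intersection is trivial we stop with $K = H$. Otherwise we replace $K$
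by the preimage of the intersection and repeat. Each replacement at least
doubles $|K|$, so there are at most $n + 1$ rounds. Every round starts from
fresh copies of the original $H$--vector, so their costs add.
\end{proof}

\section{Varieties of Solvable Groups}\label{varieties}

The two kinds of layers combine as follows. The case $c = 1$ of the hidden
subgroup assertion is in \cite{FIMSS2014}.

\begin{theorem}\label{solvable}
Fix $c$, $d$ and $e$. The finite groups $G$ for which $\gamma_{c+1}(G)$ has
derived length at most $d$ and exponent dividing $e$ form a tractable family.
In particular their hidden subgroup problem has a polynomial time quantum
algorithm.
\end{theorem}

\begin{proof}
Refine the derived series of $\gamma_{c+1}(G)$ by power subgroups. This gives a
series of length at most $d\log_2e$ whose terms are normal in $G$. Each factor
is an elementary abelian $p$--group for some $p$ dividing $e$. Remove the
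factors by Proposition \ref{layer}, and apply Theorem \ref{nilpotent} to
$G/\gamma_{c+1}(G)$.
\end{proof}

The theorem also covers the state hidden subgroup problem of \cite{BGW2025}.
There $\psi$ is fixed by $H$, and one knows only that
$|\langle\psi,\rho(g)\psi\rangle| \leqq 1 - \theta$ for $g \notin H$. The
$G$--map $L$ on $\C[G/H]$ that sends $gH$ to $(\rho(g)\psi)^{\otimes s}$ has
$\|L^*L - 1\| \leqq |G|(1-\theta)^s$. For $s$ polynomial in $n$ and $1/\theta$,
the equivariant isometry $L(L^*L)^{-1/2}$ thus sends the coset $H$ to an
$H$--vector exponentially close to $\psi^{\otimes s}$. We run the algorithm on
$\psi^{\otimes s}$.
\medskip

A {\em variety} $\gV$ is a class of groups defined by identities. It is closed
under subgroups, quotients and products. If all its groups are solvable then
their derived lengths are bounded. We now show that Theorem \ref{solvable}
reaches every such variety that does not contain the dihedral problem.
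\medskip

That problem is equivalent to the {\em hidden shift problem} in cyclic groups
\cite{EH2000}, \cite{Ku2005}: given injective functions $f_0$ and $f_1$ on
$\Z_M = \Z/M\Z$ with $f_1(x) = f_0(x+s)$, find $s$. Write
$B\wr\Z_q = B^q\rtimes\Z_q$, where $\Z_q$ permutes the factors cyclically. We
need two lemmas. The first is a routine reduction. The second belongs to
Groves' theory of solvable varieties \cite{G1971}, and we prove it for
completeness.

\begin{lemma}\label{hard}
For each fixed prime $q$, the hidden shift problem in $\Z_M$ reduces in
polynomial time to the hidden subgroup problem in $\Z_M\wr\Z_q$.
\end{lemma}

\begin{lemma}\label{groves}
Let $\gV$ be a variety of solvable groups that contains $\Z\wr\Z_q$ for no
prime $q$. Then there are $c$ and $e$ such that $\gamma_{c+1}(G)$ has exponent
dividing $e$ for every $G \in \gV$.
\end{lemma}

\begin{proof}({\rm Lemma \ref{hard}}.)
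The group $\Z_M\wr\Z_q$ acts on $\Z_M^q$ by $(x,\sigma)v = x + \sigma v$. Let
$v = (s,0,\dots,0)$, and let $f(x,\sigma)$ be the result of applying $f_0$ to
each coordinate of $x + \sigma v$. We can compute it without knowing $s$: apply
$f_1$ to coordinate $\sigma(1)$ of $x$ and $f_0$ to the others. The function
$f$ hides the stabilizer $\{(v - \sigma v,\sigma)\}$ of $v$. The first
coordinate of any nontrivial element of that subgroup is $s$.
\end{proof}

\begin{proof}({\rm Lemma \ref{groves}}.)
If $\Z \notin \gV$ then $\gV$ has finite exponent and we are done. So let
$\Z \in \gV$, and put $R = \Z[x,x^{-1}]$. Call an $R$--module $W$
{\em admissible} if $W\rtimes\Z \in \gV$, where the generator of $\Z$ acts by
$x$. Submodules, quotients and products of admissible modules are admissible.
An abelian normal subgroup $A$ of $G \in \gV$ is admissible when $x$ acts as
conjugation by an element $g$, for $(a,j) \mapsto (ag^j,j)$ embeds
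$A\rtimes\Z$ in $G\times\Z$.
\medskip

Let $J$ be the intersection of the annihilators of all admissible modules, and
let $\Sigma \subset \C^\times$ be its zero set. Then $R/J$ is admissible, so
$\zeta \in \Sigma$ if and only if $\Z[\zeta,\zeta^{-1}]$ is admissible. Passing
to the subgroups $W\rtimes j\Z$, we see that $\Sigma$ is closed under positive
powers.
\medskip

Suppose that $\zeta \in \Sigma$ has prime order $q$. Then $R/(x^q - 1)$ embeds
in $\Z\times\Z[\zeta]$ and is admissible. That puts $\Z\wr\Z_q$ in $\gV$,
contrary to hypothesis. So $\Sigma$ has no element of prime order. Hence
$J \ne 0$, the set $\Sigma$ is finite, and $\Sigma \subset \{1\}$. Thus $J$
contains a nonzero integer multiple of some $(x-1)^k$.
\medskip

Now let $G \in \gV$, write $G' = [G,G]$, and put $V = (G'/G'')\otimes\Q$. The
elements $g \in G$ act on $V$ by commuting operators with $(g-1)^k = 0$. So
$g \mapsto \log g$ is additive and $(\log g)^k = 0$. By polarization every
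product of $k$ such logarithms vanishes. In other words $G$ acts nilpotently
on $V$.
\medskip

We claim that some term of the lower central series of $G$ is a torsion group.
By induction on the derived length this holds for $G'$, so the torsion elements
of $G'$ form a normal subgroup of $G$. Dividing by it, we may assume that $G'$
is torsion free and nilpotent. The isolators of its lower central series then
form a finite series with torsion free abelian factors. Each factor embeds in a
quotient of a tensor power of $V$, so $G$ acts nilpotently on it. Therefore $G$
is nilpotent, and the claim follows.
\medskip

Apply the claim to the free group $F$ of countable rank in $\gV$, and choose
$c$ so that $\gamma_{c+1}(F)$ is torsion. Let $w_0 = [x_1,\dots,x_{c+1}]$, and
let $w_{i+1}$ be the commutator of two copies of $w_i$ in disjoint variables.
Each $w_i$ has some finite order $e_i$ in $F$, so $w_i^{e_i} = 1$ is an
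identity of $\gV$. In any $G \in \gV$ the values of $w_i$ generate term $i$ of
the derived series of $\gamma_{c+1}(G)$. So the corresponding abelian factor
has exponent dividing $e_i$. Take $e = e_0e_1\cdots e_{d-1}$, where $d$ bounds
the derived length in $\gV$.
\end{proof}

A variety that contains $\Z\wr\Z_q$ contains every $\Z_M\wr\Z_q$. So Theorem
\ref{solvable} and the two lemmas give the dichotomy.

\begin{theorem}\label{dichotomy}
Let $\gV$ be a variety of solvable groups.
\begin{itemize}
\item[\rm (a)] If $\gV$ contains $\Z\wr\Z_q$ for no prime $q$, then the hidden
subgroup problem for the finite groups in $\gV$ has a polynomial time quantum
algorithm.
\item[\rm (b)] If $\gV$ contains $\Z\wr\Z_q$ for some prime $q$, then the
dihedral hidden subgroup problem reduces in quantum polynomial time to the
hidden subgroup problem for the finite groups in $\gV$.
\end{itemize}
\end{theorem}

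\section{Appendix: Diagonal Equations}\label{appendix}

We prove Lemma \ref{diagonal}. The method is that of \cite{IS2017}, simplified
at the cost of more variables.
\medskip

Let $D \subset \F_p^\times$ be the group of $d^{\rm th}$ powers, and let
$D^\pm = D\cup(-D)$. It has at most $d$ cosets, and we can tell them apart by
exponentiation. For $S \subset \F_p^\times$, an {\em $S$--combination} is a
formal sum of some of the $v_i$ with coefficients in $S$. An {\em $S$--relation}
is a nonempty $S$--combination whose value is zero. Since $d^{\rm th}$ roots
can be extracted in expected polynomial time, it suffices to find a
$D$--relation.
\medskip

{\em Removing a coset.} Let $S$ be a union of at least two cosets of $D^\pm$,
and suppose that we can find an $S$--relation among any $K$ vectors. Write $S$
as a disjoint union $\zeta D^\pm\cup S'$. We find an $S'$--relation among any
$K^2$ vectors.
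\medskip

Split them into $K$ blocks of size $K$, and find an $S$--relation in each. In
block $j$ it reads $\zeta u_j + w_j = 0$, where $u_j$ is a $D^\pm$--combination
and $w_j$ is an $S'$--combination. If $u_j$ or $w_j$ is empty, a multiple of
this relation is an $S'$--relation. Otherwise find an $S$--relation
$\sum b_ju_j = 0$ among the values of the $u_j$. When $b_j \in S'$, the term
$b_ju_j$ is an $S'$--combination. When $b_j \in \zeta D^\pm$, replace it by the
$S'$--combination $-(b_j/\zeta)w_j$, which has the same value. The result is an
$S'$--relation.
\medskip

Linear algebra handles $S = \F_p^\times$ with $m + 1$ vectors. So we can find a
$D^\pm$--relation among any $K = (m+1)^{2^{d-1}}$ vectors. Separating the signs
gives either a $D$--relation or two disjoint nonempty $D$--combinations with
the same value. In what follows we stop as soon as a $D$--relation appears.
\medskip

{\em Doubling.} Among any $K^i$ vectors we can find $2^i$ disjoint nonempty
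$D$--combinations with a common value. For the induction step take $K$ blocks,
each with $2^{i-1}$ such combinations, and let $u_j$ be the common value in
block $j$. Find two disjoint nonempty $D$--combinations of the $u_j$ with equal
values. Substitute into both the first expression for each $u_j$, then the
second, and so on. This gives $2^i$ combinations as required.
\medskip

{\em Conclusion.} Take $i = \lceil\log_2d\rceil$. From $(m+1)K^i = k_d(m)$
vectors we obtain $m + 1$ values $u_j$, each with at least $d$ disjoint
expressions. Choose a nontrivial linear relation $\sum b_ju_j = 0$. By the
Cauchy--Davenport theorem each nonzero $b_j$ is a sum of at most $d$ elements
of $D$. Assigning these summands to different expressions for $u_j$ gives a
$D$--relation.
\medskip

It remains to find the summands. For $b \ne 0$ the equation $x^d + y^d = b$ has
$p + O(d^2\sqrt p)$ solutions, by the usual estimate for Jacobi sums. So if $p$
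is large in terms of $d$, a random $x$ extends to a solution with probability
at least $1/(2d)$. For the finitely many other $p$ we search exhaustively. This
proves Lemma \ref{diagonal}.

\end{document}
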